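\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{mdframed}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{lemcut}{Lemma~\ref{lem:cut}}

\newcommand{\emm}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\depth}{\mathsf{depth}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bd}{\boldsymbol{\delta}}
\newcommand{\Isolate}{\mbox{\textsc{Isolate}}}
\newcommand{\Ratio}{\mbox{\textsc{Ratio}}}
\newcommand{\Mean}{\mbox{\textsc{Mean}}}
\newcommand{\Sample}{\mbox{\textsc{Sample}}}

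\title{Counting and Sampling in Uniqueness for Spin Systems\\ on Graphs of Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study approximate counting and sampling for spin systems on bounded-degree graphs. For the antiferromagnetic Potts model and for proper colourings, both tasks are conjectured to be tractable throughout the uniqueness regime of the $\Delta$-regular tree. This has been confirmed on random graphs. For worst-case graphs, even those of large girth, the available methods need decay of correlations under arbitrary pinnings, which is a stronger property than uniqueness.

We show that uniqueness is enough when the graph has no short cycles. For every spin system that has uniqueness on the $\Delta$-regular tree and is not critical, there is a constant $g$ such that, on all $\Delta$-regular graphs of girth at least $g$, the partition function has a deterministic FPTAS and the Gibbs distribution can be sampled in polynomial time. For the Potts model and colourings the degrees need only be at most $\Delta$. In particular, we reach $q=\Delta+1$ colours, and the tree threshold of the antiferromagnetic Potts model for all $q$ and $\Delta$. We also prove that the Gibbs measure is unique on every infinite $\Delta$-regular graph of girth at least $g$. This last statement is known to be false without a girth assumption.

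Our algorithms delete the edges one at a time and keep exact account of the correction that each deletion leaves behind. These corrections can accumulate into dense regions, where uniqueness gives no control over conditional distributions. Instead of analysing such a region, we detach it from the graph by cutting edges at a safe distance, and we show that this process is subcritical whatever the shape of the region.
\end{abstract}

\section{Introduction}

A guiding question in approximate counting is whether the complexity of a spin system on graphs of degree $\Delta$ can be read off from its behaviour on the infinite $\Delta$-regular tree. For antiferromagnetic systems with two spins the answer is yes: there are efficient algorithms in the interior of the uniqueness regime of the tree \cite{Weitz,SST}, and the problem is NP-hard in the non-uniqueness regime \cite{Sly10,SlySun}. With three or more spins, no general algorithmic counterpart is known. In this paper, we provide one for graphs without short cycles.

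The central example is the Potts model. Given an integer $q\geq 3$, a real $B\geq 0$ and a graph $G=(V,E)$, the model gives each assignment $\sigma:V\rightarrow[q]$ the weight $B^{k}$, where $k$ is the number of edges whose endpoints receive the same colour. The sum of the weights is the partition function $Z_G$, and normalising them gives the Gibbs distribution $\mu_G$. The model is ferromagnetic if $B>1$ and antiferromagnetic if $B<1$. At $B=0$, the partition function counts proper $q$-colourings.

Uniqueness on the tree means that the spin at the root forgets the boundary condition at depth $h$ as $h$ grows. For colourings, this happens exactly when $q\geq\Delta+1$ \cite{Jonasson}. For the antiferromagnetic Potts model, the threshold is $B=(\Delta-q)/\Delta$; following partial results such as \cite{GGY,BBBR}, this was established in a recent preprint of Wu, Xu and Yang \cite{WXY}. Below the threshold, approximating $Z_G$ is NP-hard for even $q$ \cite{GSV}. It is a folklore conjecture that above the threshold one can count and sample efficiently on all graphs of maximum degree $\Delta$.

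On random graphs, the conjectured algorithms exist. Efthymiou \cite{Efthymiou} gave one for colourings of $G(n,d/n)$. Blanca, Galanis, Goldberg, \v{S}tefankovi\v{c}, Vigoda and Yang \cite{BGGSVY} sampled from the Potts model on random $\Delta$-regular graphs at all non-critical temperatures in uniqueness, within total variation distance $n^{-\delta}$ for some $\delta>0$. Both algorithms build the graph edge by edge and incur an error whenever a new edge closes a cycle. The errors have a small sum because a random graph has very few short cycles. In a graph of constant girth, every edge may contribute a constant error.

The results for worst-case graphs take a different route. Chen, Liu, Mani and Moitra \cite{CLMM} deduced rapid mixing on graphs of large girth from \emph{strong} spatial mixing on trees, which asks for decay of correlations after any set of vertices has been pinned. They verified this property for colourings with $q\geq\Delta+3$, and a deterministic algorithm in the same range was given in \cite{CFGZZ}. Strong spatial mixing for the antiferromagnetic Potts model is known in a near-optimal range \cite{BBR}; see also \cite{ChenLiu,ShaoShi} for recent work on Glauber dynamics. To our knowledge, none of these methods reaches the uniqueness threshold for general $q$ and $\Delta$. Moreover, bounds under arbitrary pinnings are not a consequence of uniqueness. Blanca, Gheissari, Park and Zhang \cite{BGPZ} exhibit a ferromagnetic Potts model in uniqueness for which pinnings create polynomially large influences. They get around this on random regular graphs by using the random-cluster representation, which is specific to the ferromagnetic case.

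In this paper, we show that no assumption about pinnings is needed, for any spin system. If the system has uniqueness on the $\Delta$-regular tree and is not critical, then there is a deterministic FPTAS and a polynomial-time sampler on \emph{every} $\Delta$-regular graph whose girth exceeds a constant. This proves the folklore conjecture, away from the critical point, for graphs of large girth. It covers in particular $(\Delta+1)$-colourings, for which Glauber dynamics need not even be irreducible. The proof also shows that uniqueness on the tree carries over to all infinite regular graphs of large girth.

\begin{remark}\label{rem:girth}
The required girth depends on the spin system and on $\Delta$, but not on the size of the graph or the accuracy. Our bound on it grows as the system approaches criticality, so we do not settle the conjecture on all graphs. At the level of generality of this paper, some condition on short cycles is unavoidable in the uniqueness statement: Sly \cite{Sly08} constructed a spin system that has uniqueness on the regular tree but not on another graph of the same degree.
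\end{remark}

Our starting point is the edge-by-edge strategy of \cite{Efthymiou,BGGSVY}, together with the cavity estimate that Bandyopadhyay and Gamarnik \cite{BG} used to approximate $\frac1n\log Z_G$ on graphs of large girth. We turn the error term in that estimate into an exact expansion. Several of the ingredients are classical: the normalisation by a fixed point of the tree recursion \cite{WJW,CC}, the splitting of an interaction into nonnegative pieces \cite{ES}, and the recursion for ratios of partition functions in the style of Kirkwood and Salsburg \cite{GK}. What is new is a way of organising the expansion so that it converges under uniqueness alone, which we explain in Section~\ref{sec:approach}.

We close by noting that, on random graphs, recent work has gone well past uniqueness for several models \cite{GZ,CWZ,GS}. Those results concern typical instances, whereas the algorithms here work for every graph that passes a simple test on its cycles.

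\section{Definitions and Main Results}

We define spin systems in Section~\ref{sec:systems} and uniqueness in Section~\ref{sec:uniqueness}. The algorithmic results are stated in Section~\ref{sec:results}, and the result on spatial mixing in Section~\ref{sec:resultsmixing}. Throughout, graphs are simple, $\Delta\geq 3$ is an integer, and $d:=\Delta-1$.

\subsection{Spin systems}\label{sec:systems}

A \emph{spin system} $\Sc$ consists of an integer $q\geq 2$, a symmetric nonnegative $q\times q$ matrix $A$ with no zero row, and a positive vector $\lambda\in\mathbb{R}^q$. For a finite graph $G=(V,E)$ and $\sigma:V\rightarrow[q]$, let
\[
w_G(\sigma)=\prod_{v\in V}\lambda(\sigma_v)\prod_{\{u,v\}\in E}A(\sigma_u,\sigma_v),\qquad Z_G=\sum_\sigma w_G(\sigma),\qquad \mu_G(\sigma)=w_G(\sigma)/Z_G.
\]
An assignment to a subset of the vertices is \emph{feasible} if it extends to a configuration of positive weight. We call $\Sc$ \emph{balanced} if $\lambda$ is constant and all rows of $A$ have the same sum. The Potts model is the balanced system in which $\lambda\equiv1$ and $A$ has $B$ on the diagonal and $1$ elsewhere.

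\begin{definition}
A graph is \emph{admissible} if it is $\Delta$-regular, or if it has maximum degree at most $\Delta$ and $\Sc$ is balanced.
\end{definition}

\subsection{Uniqueness on the tree}\label{sec:uniqueness}

Let $T_h$ be the complete $d$-ary tree of height $h$, with root $\rho$ and set of leaves $L_h$.

\begin{definition}\label{def:uniqueness}
The system $\Sc$ has \emph{uniqueness} on the $d$-ary tree if there is a probability vector $m$ with positive entries such that, for all $a\in[q]$,
\[
\lim_{h\rightarrow\infty}\ \max_{\text{feasible }\tau:L_h\rightarrow[q]}\big|\mu_{T_h}(\sigma_\rho=a\mid\sigma_{L_h}=\tau)-m(a)\big|=0.
\]
In that case, the stochastic matrix $P(a,b)=A(a,b)m(b)/(Am)(a)$ is reversible. Let $1,\theta_2,\hdots,\theta_q$ be its eigenvalues and let $\theta=\max_{i\geq2}|\theta_i|$. Uniqueness is \emph{strict} if $d\theta<1$.
\end{definition}

\begin{remark}
The derivative of the tree recursion at $m$ has spectral radius $d\theta$, so $d\theta>1$ is incompatible with uniqueness. Strictness therefore rules out only the critical case $d\theta=1$.
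\end{remark}

For a balanced system, the root of $T_h$ is uniformly distributed in the absence of conditioning, so $m$ can only be the uniform vector. For the Potts model this gives $\theta=|1-B|/(B+q-1)$. When $B<1$, the inequality $d\theta<1$ is equivalent to $B>(\Delta-q)/\Delta$.

We quote the following facts about the antiferromagnetic Potts model. There is non-uniqueness when $0\leq B<(\Delta-q)/\Delta$ \cite{GSV}. There is uniqueness when $B=0$ and $q\geq\Delta+1$ \cite{Jonasson}, and when $B\in(0,1)$ and $B>(\Delta-q)/\Delta$ \cite{WXY}.

\subsection{Counting and sampling on graphs of large girth}\label{sec:results}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Delta\geq3$ and let $\Sc$ be a spin system with strict uniqueness on the $(\Delta-1)$-ary tree. Then there are constants $g$ and $c$ such that the following hold for every admissible $n$-vertex graph $G$ of girth at least $g$ and every $\epsilon\in(0,1)$.
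\begin{enumerate}
\item\label{it:count} We have $Z_G>0$, and a deterministic algorithm computes in time $O((n/\epsilon)^c)$ a number $\hat Z$ with $\emm^{-\epsilon}Z_G\leq\hat Z\leq\emm^{\epsilon}Z_G$.
\item\label{it:sample} A randomised algorithm outputs in time $O((n/\epsilon)^c)$ a configuration whose distribution is within total variation distance $\epsilon$ of $\mu_G$.
\end{enumerate}
\end{theorem}

The system is regarded as fixed, and arithmetic operations on reals have unit cost. For the Potts model with rational $B$, every estimate is given by a polynomial-size formula in finitely many rational constants, so the running time is polynomial in the Turing model as well.

Since the Potts model is balanced, Theorem~\ref{thm:main} and the discussion in Section~\ref{sec:uniqueness} give the following.

\begin{corollary}\label{cor:potts}
Let $q,\Delta\geq3$ and let $B\in[0,1)$ be in the uniqueness regime of the $(\Delta-1)$-ary tree, with $B\neq(\Delta-q)/\Delta$. Then there is a constant $g$ such that the $q$-state Potts model with parameter $B$ has an FPTAS and a polynomial-time approximate sampler on all graphs of maximum degree at most $\Delta$ and girth at least $g$. In particular, this holds for proper $q$-colourings whenever $q\geq\Delta+1$.
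\end{corollary}

By \cite{Jonasson,WXY}, the hypothesis on $B$ amounts to $B>(\Delta-q)/\Delta$. This is the threshold at which the hardness result of \cite{GSV} for even $q$ begins. That result is stated for triangle-free graphs, and we do not study hardness at larger girth here.

The algorithms can tolerate a few short cycles.

\begin{corollary}\label{cor:cycles}
In the setting of Theorem~\ref{thm:main}, suppose that $A$ has positive entries, or that $\Sc$ is the $q$-colourings model with $q\geq\Delta+1$. Then both tasks can be carried out in time $(2^kn/\epsilon)^{O(1)}$ on every admissible graph that has at most $k$ cycles of length less than $g$.
\end{corollary}

With probability $1-o(1)$, a random $\Delta$-regular graph has at most $\log n$ cycles of length less than $g$ \cite{Wormald}. Corollary~\ref{cor:cycles} thus extends the Potts sampler of \cite{BGGSVY} to all of these systems and to every inverse-polynomial accuracy.

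\subsection{Spatial mixing on graphs of large girth}\label{sec:resultsmixing}

The same expansion transfers the decay of correlations from the tree to the graph.

\begin{theorem}\label{thm:mixing}
Let $\Delta\geq3$ and let $\Sc$ be a spin system with strict uniqueness on the $(\Delta-1)$-ary tree. Then there are constants $g$ and $c$ such that, for every finite admissible graph $G$ of girth at least $g$, all nonempty vertex sets $S,\Lambda$ and all feasible $\tau,\tau':\Lambda\rightarrow[q]$,
\[
\norm{\mu_G(\sigma_S=\cdot\mid\sigma_\Lambda=\tau)-\mu_G(\sigma_S=\cdot\mid\sigma_\Lambda=\tau')}_{\TV}\leq c\,\exp\big(4|S|-\dist(S,\Lambda)/c\big).
\]
Moreover, $\Sc$ has a unique Gibbs measure on every infinite admissible graph of girth at least $g$.
\end{theorem}

\section{Proof Approach}\label{sec:approach}

In this section, we explain how the expansion behind Theorem~\ref{thm:main} works, and why the obvious version of it fails. We first rescale the system so that every forest has partition function $1$, and we write $Y(H)$ for the rescaled partition function of a graph $H$.

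Consider an edge $e$ of $H$. Up to some depth $R$, its neighbourhood is a tree. If we fix the spins at depth $R$ and sum over the spins inside, then the presence of $e$ multiplies the result by a factor $1+\psi$, where $\psi$ is a function of the fixed spins. Uniqueness makes $\psi$ uniformly small. Hence
\begin{equation}\label{eq:crude}
Y(H)/Y(H-e)\in[1-\eta,1+\eta],
\end{equation}
where $\eta$ tends to zero as the girth grows. Replacing each ratio by $1$ approximates $\log Y(H)$ with an error that is linear in the number of edges. For an FPTAS, we have to keep $\psi$.

The function $\psi$ is sparse. Fix a large constant $h$, and group the boundary vertices into \emph{bunches}, each consisting of the vertices $h$ levels below some vertex $x$. By uniqueness, a bunch can only slightly bias the spin of $x$. Above $x$ the tree recursion is therefore almost linear, and the bias shrinks by a factor $\zeta<1/d$ per level. This allows us to write $\psi$ as a sum of terms indexed by sets of bunches, in which a bunch hanging at depth $j$ costs $\zeta^j$. Each term leaves us with the graph $H-e$ and an extra weight function $W$ of the spins on a set $D$. We call $D$ the \emph{defect}.

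It is natural to continue by fixing the spins on $D$ and repeating the argument next to it, much as in the recursive sampler of Anand and Jerrum \cite{AJ}. To reach inverse-polynomial accuracy, however, we must follow the expansion until the defect has about $\log n$ vertices. In a graph of constant girth, such a set can be dense, and a path can stay close to it for a long time. Uniqueness says nothing about the influence carried by such a path. This is where strong spatial mixing is normally used.

We avoid the issue by never working close to the defect. We only cut edges at distance exactly $r$ from $D$, where $r$ is much larger than $h$, and we continue until the $r$-neighbourhood of $D$ is detached from the rest of the graph. In the tree around each cut edge, any branch that comes near $D$ is stopped early and ends in a bunch of its own. All other branches run to depth $R$, where $R$ is much larger than $r$. A cut may enlarge the defect, and the key estimate (Lemma~\ref{lem:hazard}) bounds the total weight of doing so. Every path from a cut edge to the vicinity of $D$ has length about $r$ or more. Counting these paths from the defect outwards, their total weight is at most $|D|\,\Delta^{O(h)}(d\zeta)^{r}$, \emph{regardless of the shape of $D$}. For large $r$, the growth of the defect is therefore subcritical.

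What remains is an island with up to $\Delta^{r+1}$ vertices for each vertex of the defect. A bound on its partition function that lost a constant factor per vertex would destroy the gain $(d\zeta)^r$. But the island also has large girth. After bounding $W$ by its maximum, we can apply the crude estimate \eqref{eq:crude} and lose only $1+\eta$ per edge. The girth is chosen last, so this loss is negligible.

The outcome is a formula for $Y(H)/Y(H-e)$ in terms of similar ratios for smaller graphs. The formula is a contraction, and truncating it yields the FPTAS. All of its terms can be made nonnegative, so it also describes $\mu_H$ as a mixture. This gives the sampler without pinning any vertex.

\subsection{Organisation}

In Section~\ref{sec:properties}, we normalise the system and prove \eqref{eq:crude}. In Section~\ref{sec:expansion}, we define the expansion and bound its weights, assuming the upcoming Lemma~\ref{lem:cut} about a single cut. Sections~\ref{sec:counting} and~\ref{sec:sampling} give the counting and sampling algorithms and conclude Theorem~\ref{thm:main}. Section~\ref{sec:extensions} proves Corollary~\ref{cor:cycles} and Theorem~\ref{thm:mixing}. Finally, we prove Lemma~\ref{lem:cut} in Section~\ref{sec:tree}.

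\section{Properties of spin systems on graphs of large girth}\label{sec:properties}

For the rest of the paper, fix a system $\Sc$ with strict uniqueness, and let $m$, $P$ and $\theta$ be as in Definition~\ref{def:uniqueness}. The vector $Am$ is positive. Define
\[
z=\sum_a m(a)(Am)(a),\qquad \pi(a)=\frac{m(a)(Am)(a)}{z},\qquad K(a,b)=\frac{z\,A(a,b)}{(Am)(a)\,(Am)(b)}.
\]
Then $\pi$ is a probability vector, $K$ is symmetric and $P(a,b)=K(a,b)\pi(b)$. In particular,
\begin{equation}\label{eq:stochastic}
\sum_b K(a,b)\pi(b)=1\quad\text{for all }a\in[q].
\end{equation}
We view $P$ as a self-adjoint operator on $L^2(\pi)$, with inner product $\langle\cdot,\cdot\rangle$, and write $\pi(f)$ for the mean of a function $f$. The operator $P$ preserves the functions of mean zero and has norm $\theta$ on them.

For a graph $H$ with vertex set $V$ and a nonnegative function $W$ on $[q]^V$, let
\[
\nu_{H,W}(\sigma)=W(\sigma)\prod_{v\in V}\pi(\sigma_v)\prod_{\{u,v\}\in E(H)}K(\sigma_u,\sigma_v),\qquad Y(H,W)=\sum_\sigma\nu_{H,W}(\sigma).
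\]
When $W\equiv1$, we write $\nu_H$ and $Y(H)$. If $Y(H)>0$, we set $\bar\mu_H=\nu_H/Y(H)$.

\begin{lemma}\label{lem:normalise}
For every finite admissible graph $G$, we have $w_G=\alpha_G\,\nu_G$, where $\alpha_G>0$ is an explicit function of the numbers of vertices and edges. Hence $Z_G=\alpha_GY(G)$, and $\mu_G=\bar\mu_G$ whenever $Y(G)>0$.
\end{lemma}
\begin{proof}
Under a feasible boundary condition, the root marginal of $T_{h+1}$ is proportional to $\lambda\prod_{i=1}^d Am_i$, where $m_1,\hdots,m_d$ are the root marginals of the $d$ subtrees. Letting $h\rightarrow\infty$ gives $m=\lambda(Am)^d/z'$ for some $z'>0$. Consequently,
\begin{equation}\label{eq:gauge}
\pi(a)\,(Am)(a)^{-\Delta}=\lambda(a)/(zz').
\end{equation}
If $G$ is $\Delta$-regular, then each vertex $v$ receives the factor $(Am)(\sigma_v)^{-1}$ from exactly $\Delta$ edges. So the claim holds with $\alpha_G=(zz')^{|V|}z^{-|E|}$. If $\Sc$ is balanced, then $\pi$ is uniform and $K=A/z$, and the claim holds with $\alpha_G=(q\lambda(1))^{|V|}z^{|E|}$.
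\end{proof}

Consider a rooted tree $T$ in which some leaves other than the root are pinned to a feasible assignment. We write the conditional marginal of the root under $\bar\mu_T$ as $\pi(a)(1+\delta(a))$, and call $\delta$ the \emph{bias} of the root. Note that $\pi(\delta)=0$. The next lemma extends uniqueness to subtrees; for colourings and the Potts model it appears in \cite{Efthymiou,BGGSVY}.

\begin{lemma}\label{lem:subtree}
There is a function $\vartheta$ with $\vartheta(h)\rightarrow0$ as $h\rightarrow\infty$ such that the following holds for all $h\geq1$. Let $T$ be a subtree of $T_h$ containing the root, and pin the vertices of $T$ at depth $h$ to any feasible assignment. Then the bias of the root satisfies $\norm{\delta}_\infty\leq\vartheta(h)$.
\end{lemma}
\begin{proof}
First take $T=T_h$ and a feasible $\tau$. All unpinned vertices have degree $\Delta$, except for the root, which has degree $\Delta-1$. By \eqref{eq:gauge}, the conditional marginal of the root under $\bar\mu_{T_h}$ is therefore proportional to $\mu_{T_h}(\sigma_\rho=a\mid\sigma_{L_h}=\tau)\,(Am)(a)$. By uniqueness, it converges to $\pi$ uniformly in $\tau$. Let $\vartheta(h)$ be the largest value of $\norm{\delta}_\infty$ over all feasible $\tau$.

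For a general $T$, summing out the vertices of $T_h$ outside $T$, starting from the leaves, shows by \eqref{eq:stochastic} that $\bar\mu_T$ is a marginal of $\bar\mu_{T_h}$. The bias in $T$ is thus an average of biases in $T_h$ under feasible boundary conditions.
\end{proof}

We now compare the graphs $H$ and $H-e$. For $I\subseteq V$ and an assignment $\sigma$ to $V\setminus I$, let
\[
Y_I(H,\sigma)=\sum_{\sigma_I}\ \prod_{v\in I}\pi(\sigma_v)\prod_{\{u,v\}\in E(H):\ \{u,v\}\cap I\neq\emptyset}K(\sigma_u,\sigma_v).
\]

\begin{lemma}\label{lem:edge}
Let $e=\{u,v\}$ be an edge of $H$ and let $I$ be a set containing $u$ and $v$. Suppose that the edges of $H$ touching $I$ form a tree in which the vertices outside $I$ are leaves. If $Y_I(H-e,\sigma)=0$, then $Y_I(H,\sigma)=0$. Otherwise,
\[
Y_I(H,\sigma)=\big(1+\langle\delta_u,P\delta_v\rangle\big)\,Y_I(H-e,\sigma),
\]
where $\delta_u$ and $\delta_v$ are the biases of $u$ and $v$ in the two subtrees obtained by removing $e$.
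\end{lemma}
\begin{proof}
The first claim is immediate. For the second, the spins of $u$ and $v$ are conditionally independent once $e$ is removed. The ratio of the two sums is the expectation of $K(\sigma_u,\sigma_v)$ under this product distribution, which is $\langle1+\delta_u,P(1+\delta_v)\rangle=1+\langle\delta_u,P\delta_v\rangle$.
\end{proof}

This gives the cavity estimate of \cite{BG} in our setting.

\begin{lemma}\label{lem:crude}
Let $t\geq1$ satisfy $\vartheta(t)<1$, and let $H$ have maximum degree at most $\Delta$ and girth at least $2t+3$. Then $Y(H)>0$, and $|Y(H)/Y(H-e)-1|\leq\vartheta(t)^2$ for every edge $e$ of $H$.
\end{lemma}
\begin{proof}
Let $I$ be the set of vertices at distance less than $t$ from an endpoint of $e$. By Lemmas~\ref{lem:subtree} and~\ref{lem:edge}, we have $|Y_I(H,\sigma)-Y_I(H-e,\sigma)|\leq\vartheta(t)^2\,Y_I(H-e,\sigma)$ for all $\sigma$. Multiplying by the remaining factors of $\nu_H$ and summing over $\sigma$ gives $|Y(H)-Y(H-e)|\leq\vartheta(t)^2\,Y(H-e)$. A graph with no edges has $Y=1$, so positivity follows by induction on the number of edges.
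\end{proof}

\section{Expanding the partition function}\label{sec:expansion}

We begin by choosing the constants, in the following order. Let $\pi_{\min}=\min_a\pi(a)$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{c:zeta} Choose $\zeta$ with $\theta<\zeta<1/d$. Set $\kappa=d\zeta<1$ and $\epsilon_0=\min\{1/2,\,1-\theta/\zeta\}$.
\item\label{c:h} Choose an integer $h\geq1$ with $\emm^4\pi_{\min}^{-1/2}\vartheta(h)\leq\epsilon_0$.
\item\label{c:r} Choose an integer $r\geq h+2$ with $4\Delta^{2h+3}\kappa^{r-h-1}\leq1-\kappa$. Set $C=\Delta^{h+r+2}$ and $\eta=1/(5C)$.
\item\label{c:R} Choose an integer $R\geq1$ with $8C\kappa^R\leq1$.
\item\label{c:g} Choose an integer $t\geq1$ with $\vartheta(t)^2\leq\eta$. Set $g=2(t+h+r+R)+3$.
\end{enumerate}

In Sections~\ref{sec:expansion}--\ref{sec:sampling}, $G=(V,E)$ is any graph of maximum degree at most $\Delta$ and girth at least $g$, with a fixed order on its edges, and $H$ is a spanning subgraph of $G$. We write $\dist$ for the distance in $G$. The distance from an edge to a set is the smaller of the distances of its endpoints, and the distance to the empty set is infinite. For $U\subseteq V$, the graph $H-U$ is obtained by deleting the edges that touch $U$, and $H[U]$ by keeping only the edges inside $U$. Both have vertex set $V$. We will use the fact that a ball of radius $j$ in $G$ has at most $\Delta^{j+1}$ vertices. By Lemma~\ref{lem:crude},
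\begin{equation}\label{eq:eta}
1-\eta\leq Y(H)/Y(H-e)\leq1+\eta\qquad\text{for all $H$ and all $e\in E(H)$.}
\end{equation}

\subsection{Cutting an edge}

Let $D\subseteq V$, and let $e=\{u,v\}$ be an edge of $H$ with $\dist(e,D)\geq r$. In $H-e$, the vertices within distance $R+h$ of $u$ or $v$ induce two disjoint trees. We root them at $u$ and $v$, so that every vertex has at most $d$ children.

\begin{definition}\label{def:tips}
A vertex $x$ of these trees is a \emph{tip} if $\depth(x)=R$ or $\dist(x,D)\leq h+1$, and no proper ancestor of $x$ satisfies either condition. The \emph{bunch} $\partial_x$ of a tip is the set of its descendants exactly $h$ levels below it. For a set $J$ of tips, let $\partial_J=\bigcup_{x\in J}\partial_x$. The \emph{interior} $I$ of the cut consists of the vertices of the two trees that neither lie in a bunch nor descend from one.
\end{definition}

The roots are not tips, because $r\geq h+2$ and $R\geq1$. The parent of a tip is at distance at least $h+2$ from $D$, so every tip is at distance at least $h+1$ from $D$. It follows that
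\begin{equation}\label{eq:disjoint}
I\cap D=\emptyset.
\end{equation}
Every neighbour of $I$ in $H$ lies in $I$ or in a bunch, so Lemma~\ref{lem:edge} applies to $I$. There are at most $2d^R$ tips, and each bunch has at most $\Delta^h$ vertices. The following lemma is proved in Section~\ref{sec:tree}.

\newcommand{\statecut}{For each nonempty set $J$ of tips there is a real function $\psi_J$, depending only on the spins in $\partial_J$, such that
\[
Y_I(H,\sigma)=\Big(1+\sum_{J\neq\emptyset}\psi_J(\sigma)\Big)\,Y_I(H-e,\sigma)\qquad\text{for all }\sigma,
\]
and such that the quantity $\Psi:=\sum_{J\neq\emptyset}\emm^{4|J|}\norm{\psi_J}_\infty$ satisfies
\[
\Psi\leq\frac14\qquad\text{and}\qquad\Psi\leq\sum_{x\text{ a tip}}\zeta^{\depth(x)}.
\]
The functions $\psi_J$ can be computed in constant time from the two trees and their tips.}
\begin{lemma}\label{lem:cut}
\statecut
\end{lemma}

To make the terms nonnegative, we define
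\begin{equation}\label{eq:phi}
\phi_J=\psi_J+\norm{\psi_J}_\infty\quad\text{for }J\neq\emptyset,\qquad\qquad\phi_\emptyset=1-\sum_{J\neq\emptyset}\norm{\psi_J}_\infty.
\end{equation}
Then $0\leq\phi_J\leq2\norm{\psi_J}_\infty$ for $J\neq\emptyset$, the constant $\phi_\emptyset$ lies in $[3/4,1]$, and $\sum_J\phi_J=1+\sum_{J\neq\emptyset}\psi_J$.

Let $Q$ be the Markov kernel that keeps the spins outside $I$ and resamples $\sigma_I$ in proportion to the summands of $Y_I(H,\sigma)$. We call $Q$ the \emph{repair step} of the cut. By Lemma~\ref{lem:cut}, it is well defined whenever $Y_I(H-e,\sigma)>0$.

\begin{corollary}\label{cor:cut}
If $W\geq0$ depends only on the spins in $D$, then
\[
\nu_{H,W}=\sum_J\nu_{H-e,\,W\phi_J}\,Q,\qquad\text{and hence}\qquad Y(H,W)=\sum_JY(H-e,W\phi_J).
\]
\end{corollary}
\begin{proof}
By \eqref{eq:disjoint}, none of the functions $W$ and $\phi_J$ depends on $\sigma_I$. Lemma~\ref{lem:cut} therefore shows that $\nu_{H,W}$ and $\sum_J\nu_{H-e,W\phi_J}$ have the same marginal on $V\setminus I$. Under $\nu_{H,W}$, the conditional distribution of $\sigma_I$ given the other spins is the one used by $Q$.
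\end{proof}

\subsection{The Isolate subroutine}

A \emph{state} is a tuple $(H,D,W,s)$, where $W\geq0$ depends only on the spins in $D$, and the \emph{size} $s$ is a positive integer with $|D|\leq s\Delta^h$. The subroutine in Figure~\ref{alg:isolate} tries to detach the $r$-neighbourhood of $D$ from the rest of $H$, and it gives up when the size exceeds a level $\ell$. Each step deletes an edge, so the subroutine terminates.

\begin{figure}[ht]
\begin{mdframed}
\textbf{Algorithm} $\Isolate_\ell(H,D,W,s)$\\[-0.2cm]
\rule{6cm}{0.4pt}\\[0.1cm]
\textbf{Input:} A state $(H,D,W,s)$ and an integer $\ell\geq0$.\\
\textbf{Output:} A rooted tree of states, whose root is the input state.\\[0.25cm]
\textbf{if} $s>\ell$ \textbf{then} the root is an \emph{abandoned} leaf\\[0.1cm]
\textbf{else if} no edge of $H$ is at distance exactly $r$ from $D$ \textbf{then} the root is an \emph{isolated} leaf\\[0.1cm]
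\textbf{else}\\
\hspace*{0.5cm} Cut the first edge $e$ of $H$ with $\dist(e,D)=r$, obtaining the functions $\phi_J$ of \eqref{eq:phi}.\\
\hspace*{0.5cm} \textbf{for} each set $J$ of tips, including $J=\emptyset$:\\
\hspace*{1cm} Attach $\Isolate_\ell(H-e,\ D\cup\partial_J,\ W\phi_J,\ s+|J|)$ as a child of the root.
\end{mdframed}
\caption{\label{alg:isolate} The subroutine that detaches a defect from the graph.}
\end{figure}

Denote the state at a node $\gamma$ of the tree by $(H_\gamma,D_\gamma,W_\gamma,s_\gamma)$, and let $U_\gamma=\{x:\dist(x,D_\gamma)\leq r\}$. Let $k_\gamma$ be the number of edges of the initial graph $H$ that touch $U_\gamma$. Then
\begin{equation}\label{eq:k}
k_\gamma\leq\Delta|U_\gamma|\leq\Delta^{r+2}|D_\gamma|\leq Cs_\gamma.
\end{equation}
The defect only grows along a branch, so every edge that is cut on the way to $\gamma$ touches $U_\gamma$. In particular, there are at most $k_\gamma$ such edges.

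Let $Q_\gamma$ be the kernel that applies the repair steps of these cuts, from the last cut to the first. Applying Corollary~\ref{cor:cut} at every internal node gives
\begin{equation}\label{eq:mixture}
\nu_{H,W}=\sum_{\text{leaves }\gamma}\nu_{H_\gamma,W_\gamma}\,Q_\gamma,\qquad\qquad Y(H,W)=\sum_{\text{leaves }\gamma}Y(H_\gamma,W_\gamma).
\end{equation}

At an isolated leaf, no edge of $H_\gamma$ joins $U_\gamma$ to its complement, since such an edge would be at distance exactly $r$ from $D_\gamma$. Also, $H_\gamma-U_\gamma=H-U_\gamma$. The spins inside and outside $U_\gamma$ are therefore independent under $\nu_{H_\gamma,W_\gamma}$, and
\begin{equation}\label{eq:factor}
Y(H_\gamma,W_\gamma)=w_\gamma\,Y(H-U_\gamma),\qquad\text{where }w_\gamma:=Y(H_\gamma[U_\gamma],W_\gamma).
\end{equation}
The number $w_\gamma$ can be computed by summing over the assignments to $U_\gamma$. Applying \eqref{eq:eta} to the edges of $H_\gamma[U_\gamma]$, one at a time, gives
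\begin{equation}\label{eq:island}
w_\gamma\leq\norm{W_\gamma}_\infty\,Y(H_\gamma[U_\gamma])\leq\norm{W_\gamma}_\infty(1+\eta)^{k_\gamma}.
\end{equation}

\subsection{Aggregating the weights}

We first bound the total strength of the cuts along one branch of the tree.

\begin{lemma}\label{lem:hazard}
Let $\gamma$ be a node of the tree. Let $e_1,\hdots,e_N$ be the edges cut on the way to $\gamma$, and let $\Psi_1,\hdots,\Psi_N$ be the corresponding quantities from Lemma~\ref{lem:cut}. Then $2\sum_{j=1}^N\Psi_j\leq s_\gamma$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cut}, it suffices to bound the sum of $\zeta^{\depth(x)}$ over all pairs $(j,x)$, where $x$ is a tip of the $j$-th cut.

Each cut has at most $2d^R$ tips at depth $R$, and $N\leq Cs_\gamma$ by \eqref{eq:k}. These tips contribute at most $2Cs_\gamma\kappa^R$, which is at most $s_\gamma/4$ by \ref{c:R}.

Now consider a pair $(j,x)$ with $\depth(x)<R$. Then $x$ is within distance $h+1$ of the defect at the time of the $j$-th cut, while $e_j$ is at distance $r$ from that defect. Hence $\depth(x)\geq r-h-1$ and $\dist(x,D_\gamma)\leq h+1$. Associate with $(j,x)$ the path in $G$ that starts at $x$, climbs to the root of its tree and then crosses $e_j$. This path has $\depth(x)+1$ edges. It determines the pair $(j,x)$, because the edges $e_1,\hdots,e_N$ are distinct.

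There are at most $|D_\gamma|\Delta^{h+2}\leq s_\gamma\Delta^{2h+2}$ choices for $x$, and at most $\Delta d^i$ paths with $i+1$ edges start at a given vertex. So these pairs contribute at most
\[
s_\gamma\Delta^{2h+3}\sum_{i\geq r-h-1}(d\zeta)^i=s_\gamma\Delta^{2h+3}\,\frac{\kappa^{r-h-1}}{1-\kappa}\leq\frac{s_\gamma}{4},
\]
where the inequality is \ref{c:r}. Adding the two contributions proves the lemma.
\end{proof}

It follows that the weights of the leaves decay exponentially in their size.

\begin{lemma}\label{lem:weights}
For every state $(H,D,W,s)$ and every $\ell\geq0$, the leaves of $\Isolate_\ell(H,D,W,s)$ satisfy
\[
\sum_\gamma\norm{W_\gamma}_\infty\,\emm^{3s_\gamma}\leq\norm{W}_\infty\,\emm^{4s}.
\]
\end{lemma}
\begin{proof}
Walk down the tree at random, choosing at each internal node the child $J$ with probability proportional to $\emm^{4|J|}\norm{\phi_J}_\infty$. By \eqref{eq:phi}, these weights sum to at most $1+2\Psi\leq\emm^{2\Psi}$. Suppose that the leaf $\gamma$ is reached through the sets $J_1,\hdots,J_N$, so that $\sum_j|J_j|=s_\gamma-s$. By Lemma~\ref{lem:hazard}, the walk ends at $\gamma$ with probability at least
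\[
\prod_{j=1}^N\emm^{4|J_j|-2\Psi_j}\norm{\phi_{J_j}}_\infty\geq\emm^{3s_\gamma-4s}\prod_{j=1}^N\norm{\phi_{J_j}}_\infty.
\]
These probabilities sum to $1$, and $\norm{W_\gamma}_\infty\leq\norm{W}_\infty\prod_j\norm{\phi_{J_j}}_\infty$. The lemma follows.
\end{proof}

\section{Algorithm for counting}\label{sec:counting}

In this section, we prove the first part of Theorem~\ref{thm:main}. We describe the algorithm in Section~\ref{sec:countalg}, bound its error and running time in Section~\ref{sec:counterror}, and put these together in Section~\ref{sec:combine}.

\subsection{The Algorithm}\label{sec:countalg}

The algorithm consists of the two procedures in Figure~\ref{alg:count}, which call each other. The procedure $\Ratio$ estimates $Y(H)/Y(H-e)$ by cutting $e$ with an empty defect. The procedure $\Mean$ estimates $Y(H,W)/Y(H)$ using \eqref{eq:mixture} and \eqref{eq:factor}. Every leaf has $s_\gamma\geq1$, so the level decreases with each round of the recursion.

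\begin{figure}[ht]
\begin{mdframed}
\textbf{Algorithm} $\Ratio_\ell(H,e)$\\[-0.2cm]
\rule{6cm}{0.4pt}\\[0.1cm]
\textbf{if} $\ell=0$ \textbf{then return} $1$\\[0.1cm]
Cut $e$ with $D=\emptyset$, obtaining the functions $\phi_J$ of \eqref{eq:phi}.\\[0.1cm]
\textbf{return} the point of $[1-\eta,1+\eta]$ closest to $\phi_\emptyset+\sum_{J\neq\emptyset}\Mean_\ell(H-e,\partial_J,\phi_J,|J|)$.\\[0.45cm]
\textbf{Algorithm} $\Mean_\ell(H,D,W,s)$\\[-0.2cm]
\rule{6cm}{0.4pt}\\[0.1cm]
Run $\Isolate_\ell(H,D,W,s)$, and set $\hat p_\gamma=0$ for every abandoned leaf $\gamma$.\\[0.1cm]
\textbf{for} each isolated leaf $\gamma$:\\
\hspace*{0.5cm} Let $f_1,\hdots,f_{k_\gamma}$ be the edges of $H$ touching $U_\gamma$, and let $H_i=H-\{f_1,\hdots,f_i\}$.\\
\hspace*{0.5cm} Compute $w_\gamma$ by brute force, and set $\hat p_\gamma=w_\gamma\big/\prod_{i=1}^{k_\gamma}\Ratio_{\ell-s_\gamma}(H_{i-1},f_i)$.\\[0.1cm]
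\textbf{return} $\sum_\gamma\hat p_\gamma$.
\end{mdframed}
\caption{\label{alg:count} The procedures that estimate ratios of partition functions.}
\end{figure}

\subsection{Bounding the error and the running time}\label{sec:counterror}

For a leaf $\gamma$ of $\Isolate_\ell(H,D,W,s)$, let $p_\gamma=Y(H_\gamma,W_\gamma)/Y(H)$. By \eqref{eq:mixture}, these numbers sum to $Y(H,W)/Y(H)$.

\begin{lemma}\label{lem:error}
The following hold for every integer $\ell\geq0$.
\begin{enumerate}[label=(\alph*)]
\item\label{it:a} For every state $(H,D,W,s)$, we have $\sum_\gamma|\hat p_\gamma-p_\gamma|\leq C\norm{W}_\infty\emm^{4s-\ell}$.
\item\label{it:b} For every $H$ and $e\in E(H)$, we have $|\Ratio_\ell(H,e)-Y(H)/Y(H-e)|\leq\emm^{-\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\ell$. Suppose that \ref{it:b} holds at all levels below $\ell$. By \eqref{eq:k} and the choice $\eta=1/(5C)$, every leaf satisfies
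\begin{equation}\label{eq:loss}
(1+\eta)^{k_\gamma}(1-\eta)^{-k_\gamma-1}\leq\emm^{\eta(3k_\gamma+2)}\leq\emm^{s_\gamma}.
\end{equation}

Let $\gamma$ be an abandoned leaf. The graph $H_\gamma$ is obtained from $H$ by at most $k_\gamma$ cuts, and $s_\gamma>\ell$. So \eqref{eq:eta} and \eqref{eq:loss} give
\[
|\hat p_\gamma-p_\gamma|=p_\gamma\leq\norm{W_\gamma}_\infty\frac{Y(H_\gamma)}{Y(H)}\leq\norm{W_\gamma}_\infty\emm^{s_\gamma}\leq\norm{W_\gamma}_\infty\emm^{2s_\gamma-\ell}.
\]

Let $\gamma$ be an isolated leaf. By \eqref{eq:factor}, we have $p_\gamma=w_\gamma/\prod_ix_i$, where $x_i=Y(H_{i-1})/Y(H_i)$. The algorithm replaces $x_i$ by an estimate $\hat x_i$, and $|\hat x_i-x_i|\leq\emm^{s_\gamma-\ell}$ by the induction hypothesis. Both numbers lie in $[1-\eta,1+\eta]$. Replacing the factors one at a time, and then using \eqref{eq:k}, \eqref{eq:island} and \eqref{eq:loss}, we obtain
\[
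|\hat p_\gamma-p_\gamma|\leq w_\gamma\,k_\gamma(1-\eta)^{-k_\gamma-1}\emm^{s_\gamma-\ell}\leq Cs_\gamma\norm{W_\gamma}_\infty\emm^{2s_\gamma-\ell}\leq C\norm{W_\gamma}_\infty\emm^{3s_\gamma-\ell}.
\]
Summing over all leaves and applying Lemma~\ref{lem:weights} proves \ref{it:a} at level $\ell$.

For $\ell=0$, part \ref{it:b} follows from \eqref{eq:eta}. Let $\ell\geq1$. By Corollary~\ref{cor:cut},
\[
\frac{Y(H)}{Y(H-e)}=\phi_\emptyset+\sum_{J\neq\emptyset}\frac{Y(H-e,\phi_J)}{Y(H-e)}.
\]
Since the defect is empty, all tips have depth $R$, and so $\Psi\leq2\kappa^R$. By \ref{it:a} and \ref{c:R}, the total error over the leaves of all the calls to $\Mean_\ell$ is at most
\begin{equation}\label{eq:total}
\sum_{J\neq\emptyset}C\norm{\phi_J}_\infty\emm^{4|J|-\ell}\leq2C\Psi\,\emm^{-\ell}\leq4C\kappa^R\emm^{-\ell}\leq\emm^{-\ell}.
\end{equation}
The true ratio lies in $[1-\eta,1+\eta]$, so moving to the closest point of this interval cannot increase the error. This proves \ref{it:b}.
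\end{proof}

\begin{lemma}\label{lem:time}
Suppose that $W$ can be evaluated in polynomial time. Then $\Ratio_\ell$ and $\Mean_\ell$ run in time $\emm^{O(\ell)}n^{O(1)}$, where $n=|V|$.
\end{lemma}
\begin{proof}
By \eqref{eq:k}, a node of size $s$ lies at depth at most $Cs$ in the tree built by $\Isolate_\ell$. Each node has at most $2^{2d^R}$ children. So there are $\emm^{O(s)}$ nodes of size $s$, and only nodes of size at most $\ell$ have children. An isolated leaf of size $s$ requires a sum over $q^{|U_\gamma|}=\emm^{O(s)}$ assignments and at most $Cs$ calls to $\Ratio_{\ell-s}$.

Measure time in units of a suitable polynomial in $n$, and let $\mathsf{t}(\ell)$ be the worst-case time of either procedure at level $\ell$. Then $\mathsf{t}(0)\leq1$ and, for some constant $b\geq1$ and all $\ell\geq1$,
\[
\mathsf{t}(\ell)\leq\sum_{s=1}^{\ell}b^s\big(1+\mathsf{t}(\ell-s)\big).
\]
By induction, $\mathsf{t}(\ell)\leq2(4b)^\ell\sum_{s\geq1}4^{-s}\leq(4b)^\ell$.
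\end{proof}

\subsection{Combining the pieces --- Proof of Theorem~\ref{thm:main}, part~\ref{it:count}}\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part~\ref{it:count}]
By Lemmas~\ref{lem:normalise} and~\ref{lem:crude}, we have $Z_G=\alpha_GY(G)>0$. Deleting the edges of $G$ one at a time expresses $Y(G)$ as a product of $|E|\leq\Delta n/2$ ratios of the form $Y(H)/Y(H-e)$. Estimate each of them by $\Ratio_\ell$ with $\ell=\lceil\ln(\Delta n/\epsilon)\rceil$.

All ratios and estimates are at least $1/2$. By Lemma~\ref{lem:error}, the logarithm of each estimate is therefore within $2\emm^{-\ell}$ of the logarithm of the ratio. The total error in $\ln Y(G)$ is at most $\Delta n\,\emm^{-\ell}\leq\epsilon$. The running time is $(n/\epsilon)^{O(1)}$ by Lemma~\ref{lem:time}.
\end{proof}

\section{Algorithm for sampling}\label{sec:sampling}

Pinning a vertex would take us outside the class of instances that we can count, so the usual reduction from sampling to counting is not available. We use the mixture \eqref{eq:mixture} instead. The algorithm in Figure~\ref{alg:sample} selects a term of the expansion, samples the island and the rest of the graph separately, and then restores the edges that were cut.

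\begin{figure}[ht]
\begin{mdframed}
\textbf{Algorithm} $\Sample_\ell(H)$\\[-0.2cm]
\rule{6cm}{0.4pt}\\[0.1cm]
\textbf{if} $H$ has no edges \textbf{then return} independent spins with distribution $\pi$\\[0.1cm]
Cut the first edge $e$ of $H$ with $D=\emptyset$, obtaining the functions $\phi_J$ and the repair step $Q$.\\[0.1cm]
Run $\Mean_\ell(H-e,\partial_J,\phi_J,|J|)$ for all $J\neq\emptyset$, and collect the leaves $\gamma$ of all these runs.\\[0.1cm]
Choose the symbol $\ast$ or a leaf $\gamma$, with probabilities proportional to $\phi_\emptyset$ and $\hat p_\gamma$.\\[0.1cm]
\textbf{if} $\ast$ is chosen \textbf{then} let $\sigma=\Sample_\ell(H-e)$\\[0.1cm]
\textbf{else}\\
\hspace*{0.5cm} Let $\sigma=\Sample_\ell((H-e)-U_\gamma)$.\\
\hspace*{0.5cm} Redraw the spins in $U_\gamma$ in proportion to $\nu_{H_\gamma[U_\gamma],W_\gamma}$, by brute force.\\
\hspace*{0.5cm} Apply $Q_\gamma$ to $\sigma$.\\[0.1cm]
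Apply $Q$ to $\sigma$ and \textbf{return} the result.
\end{mdframed}
\caption{\label{alg:sample} The sampling algorithm. Abandoned leaves have $\hat p_\gamma=0$ and are never chosen.}
\end{figure}

\begin{lemma}\label{lem:sample}
For every $\ell\geq1$, the output of $\Sample_\ell(H)$ is within total variation distance $2|E(H)|\emm^{-\ell}$ of $\bar\mu_H$.
\end{lemma}
\begin{proof}
We use induction on the number of edges. The output is exact when there are none. Otherwise, Corollary~\ref{cor:cut} and \eqref{eq:mixture} give
\begin{equation}\label{eq:samplemixture}
\frac{\nu_H}{Y(H-e)}=\phi_\emptyset\,\bar\mu_{H-e}\,Q+\sum_{\gamma:\ p_\gamma>0}p_\gamma\,\frac{\nu_{H_\gamma,W_\gamma}}{Y(H_\gamma,W_\gamma)}\,Q_\gamma Q,
\end{equation}
where $\gamma$ ranges over the leaves of all the runs. An exact sample from $\bar\mu_H$ can thus be obtained by choosing $\ast$ or $\gamma$ in proportion to $\phi_\emptyset$ and $p_\gamma$, and then sampling from the corresponding distribution in \eqref{eq:samplemixture}.

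The weights $\phi_\emptyset$ and $p_\gamma$ sum to $Y(H)/Y(H-e)\geq1/2$, and $\sum_\gamma|\hat p_\gamma-p_\gamma|\leq\emm^{-\ell}$ by \eqref{eq:total}. Hence the choice made by the algorithm is within total variation distance $2\emm^{-\ell}$ of the exact choice.

At an isolated leaf, the normalisation of $\nu_{H_\gamma,W_\gamma}$ is the product of two distributions: the one that the algorithm uses on $U_\gamma$, and the marginal of $\bar\mu_{(H-e)-U_\gamma}$ outside $U_\gamma$. So, given the choice, the only further error comes from the recursive call. There is exactly one such call, and its graph has fewer edges than $H$. The lemma follows from the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part~\ref{it:sample}]
Run $\Sample_\ell(G)$ with $\ell=\lceil\ln(\Delta n/\epsilon)\rceil$. By Lemmas~\ref{lem:normalise} and~\ref{lem:sample}, the output is within total variation distance $\epsilon$ of $\mu_G$. There are at most $|E|$ recursive calls. In each of them, the calls to $\Mean_\ell$ take time $\emm^{O(\ell)}n^{O(1)}$ by Lemma~\ref{lem:time}. The set $U_\gamma$ has $O(\ell)$ vertices, and there are $O(\ell)$ repair steps, each involving $O(1)$ vertices. The total time is $(n/\epsilon)^{O(1)}$.
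\end{proof}

\section{Short cycles and spatial mixing}\label{sec:extensions}

\subsection{Proof of Corollary~\ref{cor:cycles}}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
Delete one edge from each cycle of length less than $g$. Let $F$ be the set of deleted edges, which we may assume to be nonempty, and let $G'=G-F$. We use $G'$ as the ambient graph of Sections~\ref{sec:expansion}--\ref{sec:sampling}. Note that the algorithms there approximate $Y(G')$ and $\bar\mu_H$ whether or not $G'$ is admissible.

Let $D$ be the set of endpoints of $F$, and let $W(\sigma)=\prod_{\{u,v\}\in F}K(\sigma_u,\sigma_v)$. Then $(G',D,W,2k)$ is a state, $\norm{W}_\infty\leq\emm^{O(k)}$ and $\nu_G=\nu_{G',W}$.

We claim that $p:=Y(G)/Y(G')$ is at least $\emm^{-O(k)}$. This is clear if $A$ has positive entries. For colourings, restore the edges of $F$ one at a time. Just before $\{u,v\}$ is restored, $u$ has degree at most $\Delta-1$, so it has at least two available colours given the colours of all other vertices. Hence $\sigma_u\neq\sigma_v$ with probability at least $1/2$. Since $K(a,b)\geq1$ for $a\neq b$, restoring the edge multiplies $Y$ by at least $1/2$, which proves the claim.

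By Lemma~\ref{lem:error}, for some $\ell=O(k+\log(n/\epsilon))$ the leaves of $\Mean_\ell(G',D,W,2k)$ satisfy $\sum_\gamma|\hat p_\gamma-p_\gamma|\leq\epsilon p/4$. Thus $\sum_\gamma\hat p_\gamma$ approximates $p$ within a factor $\emm^{\pm\epsilon/2}$. Multiplying by an equally accurate estimate of $Y(G')$ and by $\alpha_G$ gives the required estimate of $Z_G$.

To sample, choose a leaf in proportion to $\hat p_\gamma$, and run $\Sample$ on $G'-U_\gamma$ with accuracy $\epsilon/2$. Then redraw the spins in $U_\gamma$ and apply $Q_\gamma$, as in Figure~\ref{alg:sample}. By \eqref{eq:mixture}, the total variation error is at most $\epsilon/4+\epsilon/2$. The bound on the running time follows from Lemma~\ref{lem:time}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mixing}}

The idea is that $\Mean_\ell$ only looks at a bounded neighbourhood of the defect, and that its analysis is unaffected by a boundary condition outside this neighbourhood.

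\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
We prove the inequality for $\bar\mu_G$, where $G$ is any finite graph of maximum degree at most $\Delta$ and girth at least $g$. By Lemma~\ref{lem:normalise}, this includes the admissible graphs.

Say that an edge is \emph{used} by a computation if, at some point of the recursion, it is cut or passed to $\Ratio$. We claim that all edges used by $\Mean_\ell(H,D,W,s)$ have both endpoints within distance $2g\ell$ of $D$. A cut that enlarges the defect increases the size, and it adds vertices within distance $r+1+R+h\leq g$ of the current defect. So $D_\gamma$ lies within distance $g(s_\gamma-s)\leq g(s_\gamma-1)$ of $D$, and the edges touching $U_\gamma$ lie within distance $gs_\gamma$ of $D$. This covers the edges cut by $\Isolate_\ell$ and the edges $f_i$, because they arise at nodes with $s_\gamma\leq\ell$. A call $\Ratio_{\ell-s_\gamma}(\cdot,f_i)$ runs $\Mean_{\ell-s_\gamma}$ on defects within distance $g$ of $f_i$. By induction, the edges that it uses lie within distance $gs_\gamma+g+2g(\ell-s_\gamma)\leq2g\ell$ of $D$, as claimed.

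Fix a feasible $\tau:\Lambda\rightarrow[q]$, and define $Y^\tau$ in the same way as $Y$, except that the sum is restricted to configurations with $\sigma_\Lambda=\tau$. Then $Y^\tau(H)>0$ for every spanning subgraph $H$ of $G$. Inequality \eqref{eq:eta} and Corollary~\ref{cor:cut} were proved by summing over spins within distance $g$ of $e$, with all other spins fixed. They therefore hold for $Y^\tau$ whenever $\dist(e,\Lambda)>g$. Likewise, $Y^\tau(H_\gamma,W_\gamma)=w_\gamma Y^\tau(H-U_\gamma)$ whenever $U_\gamma\cap\Lambda=\emptyset$. The bound \eqref{eq:island} and Lemma~\ref{lem:weights} do not involve $\tau$. These are the only facts needed in the proof of Lemma~\ref{lem:error}. Hence that lemma holds with $Y^\tau$ in place of $Y$, as long as the used edges and the sets $U_\gamma$ of the isolated leaves are at distance more than $g$ from $\Lambda$.

Let $W$ be the indicator of any event depending on $\sigma_S$. If $\dist(S,\Lambda)>2g\ell+g$, then we obtain
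\[
\Big|\frac{Y^\tau(G,W)}{Y^\tau(G)}-\Mean_\ell(G,S,W,|S|)\Big|\leq C\,\emm^{4|S|-\ell}.
\]
The first term is the conditional probability of the event, and the second does not depend on $\tau$. Taking $\ell$ as large as possible proves the inequality of the theorem when $\dist(S,\Lambda)>g$. For smaller distances, it holds trivially once $c$ is large enough.

Now let $G$ be an infinite admissible graph of girth at least $g$, and let $S$ be a finite set of vertices. Let $I$ be the set of vertices within distance $j$ of $S$, and let $H$ be the finite graph formed by $I$ and the edges touching $I$. By the argument of Lemma~\ref{lem:normalise}, the conditional distribution of $\sigma_I$ given the outside spins, under any Gibbs measure, is $\bar\mu_H$ conditioned on the spins in $V(H)\setminus I$. Letting $j\rightarrow\infty$ in the inequality just proved shows that all Gibbs measures have the same marginal on $S$. At least one Gibbs measure exists, by compactness and Lemma~\ref{lem:crude}.
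\end{proof}

\section{Analysing the tree recursion}\label{sec:tree}

It remains to prove Lemma~\ref{lem:cut}, which we first restate. We keep the notation of Definition~\ref{def:tips}.

\begin{lemcut}
\statecut
\end{lemcut}

The proof runs the tree recursion in an algebra that records which bunches each term depends on. The biases at the tips are small by uniqueness, so the linear part of the recursion dominates in the norm of this algebra.

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
For $y:[q]\rightarrow\mathbb{R}$, let $|y|=\pi_{\min}^{-1/2}\norm{y}_{L^2(\pi)}$. Then $\norm{y}_\infty\leq|y|$, and hence $|yy'|\leq|y|\,|y'|$. Regarding $\pi(y)$ as a constant function, we have $|\pi(y)|\leq|y|$ and $|y-\pi(y)|\leq|y|$. If $\pi(y)=0$, then $|Py|\leq\theta|y|$.

Consider families $f=(f_J)_J$ indexed by the sets of tips, where $f_J$ is a real function of the spins in $\partial_J$ and of one further argument $a\in[q]$. We add families componentwise, and define
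\[
(ff')_J=\sum_{J_1\cup J_2=J}f_{J_1}f'_{J_2},\qquad\qquad\norm{f}=\sum_J\emm^{4|J|}\max_\sigma|f_J(\sigma,\cdot)|.
\]
This is a finite-dimensional commutative algebra, and $\norm{ff'}\leq\norm{f}\,\norm{f'}$. Its unit has $\emptyset$-component equal to $1$ and all other components zero. The operators $P$ and $\pi(\cdot)$ act on the argument $a$ of each component, and they satisfy the same bounds for $\norm{\cdot}$ as for $|\cdot|$. For each $\sigma$, the \emph{evaluation} $f\mapsto\sum_Jf_J(\sigma,\cdot)$ is an algebra homomorphism that commutes with $P$ and $\pi(\cdot)$. Its value has supremum norm at most $\norm{f}$.

We define a family $\bd_x$ for every vertex $x$ that is a tip or has no tip among its ancestors, working upwards. Each $\bd_x$ will satisfy $\pi(\bd_x)=0$, have zero $\emptyset$-component, and obey
\begin{equation}\label{eq:induct}
\norm{\bd_x}\leq\epsilon_0\sum_{\text{tips $y$ in the subtree of $x$}}\zeta^{\depth(y)-\depth(x)}\leq\epsilon_0.
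\end{equation}
The second inequality always holds, because no tip descends from another, each vertex has at most $d$ children, and $d\zeta<1$.

Let $x$ be a tip. The only nonzero component of $\bd_x$ is the one indexed by $\{x\}$. We take it to be the bias of $x$ in the subtree between $x$ and its bunch, with $\partial_x$ pinned to $\sigma$. If this pinning is infeasible for the subtree, we take the component to be $0$. By Lemma~\ref{lem:subtree} and \ref{c:h}, we have $\norm{\bd_x}\leq\emm^4\pi_{\min}^{-1/2}\vartheta(h)\leq\epsilon_0$, as required.

Let $x$ be one of the other vertices, and let $y$ range over its children. Write
\[
\prod_y(1+P\bd_y)=1+f+f',\qquad\text{where }f=\sum_yP\bd_y,
\]
and set $\beta=\theta\sum_y\norm{\bd_y}$. By \eqref{eq:induct} for the children, $\beta\leq\theta d\epsilon_0\leq\epsilon_0\leq1/2$. We have $\pi(f)=0$, $\norm{f}\leq\beta$ and $\norm{f'}\leq\emm^\beta-1-\beta\leq\beta^2$. Define
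\[
\bd_x=\big(f+f'-\pi(f')\big)\sum_{j\geq0}\big(-\pi(f')\big)^j.
\]
The series converges and does not depend on $a$, so $\pi(\bd_x)=0$. By \ref{c:zeta},
\[
\norm{\bd_x}\leq\frac{\beta+\beta^2}{1-\beta^2}=\frac{\beta}{1-\beta}\leq\frac{\theta}{1-\epsilon_0}\sum_y\norm{\bd_y}\leq\zeta\sum_y\norm{\bd_y},
\]
which gives \eqref{eq:induct} for $x$.

Now let $(\psi_J)_J=\pi(\bd_u\,P\bd_v)$. The components of this family do not depend on $a$, and its $\emptyset$-component is zero. Moreover,
\[
\Psi\leq\norm{\pi(\bd_u\,P\bd_v)}\leq\norm{\bd_u}\,\norm{\bd_v}.
\]
Both bounds on $\Psi$ follow from \eqref{eq:induct} and $\epsilon_0\leq1/2$.

Next, we verify the identity for $Y_I$. Fix $\sigma$. If the pinning of some bunch is infeasible for its subtree, then both sides are zero. Otherwise, let $\delta_x$ be the evaluation of $\bd_x$ at $\sigma$. At a tip, $\delta_x$ is the bias of $x$. At the other vertices, our definition gives
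\begin{equation}\label{eq:recursion}
1+\delta_x=\frac{\prod_y(1+P\delta_y)}{\pi\big(\prod_y(1+P\delta_y)\big)},
\end{equation}
with a denominator of at least $1-\beta^2>0$. This is the tree recursion for the biases. By induction, the pinning is feasible for the subtree of every such $x$, and $\delta_x$ is the bias of $x$ in that subtree. Hence $\sum_J\psi_J(\sigma)=\langle\delta_u,P\delta_v\rangle$, and the identity follows from Lemma~\ref{lem:edge}.

Finally, for any set $J'$ of tips, the partial sum $f\mapsto\sum_{J\subseteq J'}f_J(\sigma,\cdot)$ is also a homomorphism. So $\sum_{J\subseteq J'}\psi_J(\sigma)$ is obtained by running \eqref{eq:recursion} with $\delta_x$ replaced by $0$ at the tips outside $J'$. The individual functions $\psi_J$ are recovered by inclusion--exclusion. The trees have bounded size, so this takes constant time.
\end{proof}

\end{document}
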